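\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\Q{\mathbf{Q}}
\def\Z{\mathbf{Z}}
\def\F{\mathbf{F}}
\def\OL{\mathcal{O}}
\def\G{\mathcal{G}}
\def\CC{\mathcal{C}}
\def\m{\mathfrak{m}}
\def\p{\mathfrak{p}}
\def\q{\mathfrak{q}}
\def\so{\mathfrak{so}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\SO{\mathrm{SO}}
\def\PGL{\mathrm{PGL}}
\def\PSL{\mathrm{PSL}}
\def\ad{\mathrm{ad}}
\def\Gal{\mathrm{Gal}}
\def\Qbar{\overline{\Q}}
\def\Zbar{\overline{\Z}}
\def\rhobar{\overline{\rho}}
\def\rbar{\overline{r}}
\def\sbar{\overline{s}}
\def\eps{\epsilon}
\def\RGL{R^{\Box}_{\GL}}
\def\RSO{R^{\Box}_{\SO}}

\begin{document}

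\title{Even Galois Representations and Mazur's dimension conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Under a hypothesis on the image and a hypothesis at $p$, we show that the
fixed determinant deformation ring of an \emph{even} two-dimensional mod-$p$
representation of $\Gal(\Qbar/\Q)$ has Krull dimension at most two, for any
finite set of ramified primes. Mazur's conjecture predicts dimension one, and
odd representations have dimension three. More generally, we show that an
orthogonal representation of odd rank over a totally real field has a deformation
ring of the largest possible dimension only if it is totally odd.
\end{abstract}
\maketitle

\section{Introduction}

Fix an odd prime $p$ and a finite extension $E/\Q_p$, with ring of integers $\OL$,
uniformizer $\varpi$, and residue field $k$. Let $S$ be a finite set of primes
containing $p$, let $G_{\Q,S}$ be the Galois group of the maximal extension of $\Q$
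unramified outside $S$ and $\infty$, and consider a continuous absolutely
irreducible representation
$$\rhobar: G_{\Q,S} \rightarrow \GL_2(k).$$
Write $R(\rhobar)$ for the $\OL$-algebra classifying the deformations of $\rhobar$
whose determinant is the Teichm\"uller lift $\psi$ of $\det \rhobar$. No condition
is imposed at the primes in $S$. Mazur~\cite{Mazur} obtained a lower bound for the
dimension of $R(\rhobar)/\varpi$ from the global Euler characteristic formula, and the
\emph{dimension conjecture} asserts that this bound is attained (see~\cite{Gouvea}).
It implies that
$$\dim R(\rhobar) = \begin{cases} 3 & \text{if $\rhobar$ is odd,} \\
1 & \text{if $\rhobar$ is even.} \end{cases}$$

For odd $\rhobar$, one can compare $R(\rhobar)$ with a Hecke algebra, and the
conjecture is known in great generality. See~\cite{BoDense, Allen}, and~\cite{Zhang}
for the residually reducible analogue. For even $\rhobar$ there are no such modular
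forms, and much less is known. Particular even deformation rings have been
studied by Ramakrishna~\cite{R}, B\"ockle~\cite{BoEven}, and Uttenthal~\cite{U1,U2}.
For general $S$, Allen and Calegari~\cite{AC} proved that the global deformation ring
is finite over the local deformation ring at $p$. Their theorem does not distinguish
between the two parities, and so it cannot give a bound smaller than $3$. We know of no
earlier result which, for general $S$, prevents an even deformation space from being as
large as an odd one. Our first theorem does this. Here $\omega$ is the reduction of the
cyclotomic character $\eps$, and $G_p$ is a decomposition group at $p$.

\begin{theorem} \label{theorem:Q}
Let $p > 7$, and let $\rhobar: G_{\Q,S} \rightarrow \GL_2(k)$ be even. Assume that:
\begin{enumerate}
\item The restriction of $\ad^0 \rhobar$ to $G_{\Q(\zeta_p)}$ is absolutely irreducible.
\item No twist of $\rhobar|G_p$ over $\overline{k}$ has the shape
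$\displaystyle{\left(\begin{matrix} 1 & * \\ 0 & \omega \end{matrix}\right)}$.
\end{enumerate}
Then $\dim R(\rhobar) \le 2$.
\end{theorem}

Thus the characteristic zero deformations of $\rhobar$ with fixed determinant form
at most a curve, however large $S$ may be. We do \emph{not} prove the dimension
conjecture for even representations: our bound exceeds the predicted value by one.
Condition~(1) holds whenever the projective image of $\rhobar$ is $S_4$ or $A_5$, or
contains $\PSL_2(\F_p)$.

\medskip

The proof only uses the orthogonal representation $\ad^0 \rhobar$, and it works in any odd
rank. Let $n = 2m+1 \ge 3$, let $\SO_n$ be the group of matrices with ${}^t g g = 1$ and
$\det g = 1$, and put
$$b = m^2 + m = (n^2 - 1)/4,$$
the dimension of a Borel subgroup of $\SO_n$. Let $F$ be a totally real field, let $S$ be a
finite set of finite places containing those above $p$, and let
$\rbar: G_{F,S} \rightarrow \SO_n(k)$ be absolutely irreducible. Its $\SO_n$-valued
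deformations are classified by an $\OL$-algebra $R(\rbar)$ (see~\cite{Til}). For a real place
$v$ with complex conjugation $c_v$, let $t_v \in \Z$ be the multiplicity of $+1$ minus
the multiplicity of $-1$ as an eigenvalue of $\rbar(c_v)$. We call $\rbar$
\emph{totally odd} if $t_v = \pm 1$ for every $v$. The $(-1)$-eigenspace of $c_v$ on
$\so_n$ has dimension $(n^2 - t_v^2)/4$, so obstruction theory and the Euler characteristic
formula give
\begin{equation} \label{eq:lower}
\dim R(\rbar) \ \ge \ 1 + \sum_{v | \infty} \frac{n^2 - t_v^2}{4}.
\end{equation}

\begin{theorem} \label{theorem:main}
Let $p \ge 2(n+1)$, and let $\rbar: G_{F,S} \rightarrow \SO_n(k)$ satisfy the following
conditions.
\begin{enumerate}
\item The restriction of $\rbar$ to $G_{F(\zeta_p)}$ is absolutely irreducible.
\item For each $v|p$, we have $H^2(G_{F_v}, \so_n(k)) = 0$.
\item For each $v|p$, there is a lift of $\rbar|G_{F_v}$ to $\SO_n(\Zbar_p)$ which, as an
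$n$-dimensional representation, is potentially diagonalizable with distinct Hodge--Tate
weights.
\end{enumerate}
Then $\dim R(\rbar) \le 1 + b\,[F:\Q]$, with equality if and only if $\rbar$ is totally odd.
\end{theorem}

\begin{remark}
Condition~(3) is automatic for $n = 3$ (Lemma~\ref{lemma:three}). The point of the theorem
is the strict inequality when $\rbar$ is not totally odd. If $|t_v| = 3$ at one real place and
$|t_v| = 1$ at the others, then our bound is one more than the right hand side
of~\eqref{eq:lower}.
\end{remark}

The strategy is to show that a family of maximal dimension must contain a potentially
automorphic point. A potentially diagonalizable component has codimension $b\,[F_v:\Q_p]$ in
the local lifting space at $v|p$. That space is regular, so imposing such a component at
every $v|p$ lowers the global dimension by at most $b\,[F:\Q]$. This use of intersection
theory is due to Allen~\cite{Allen}, who applied it to find automorphic points on the
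components of odd polarized deformation rings. We next show that the resulting ring is finite
over $\OL$. Since $\rbar$ need not have any orthogonal geometric lift, we compare it with an
auxiliary conjugate self-dual lift over a CM field, lying on the same local components. This
step rests on the theorems of Barnet-Lamb, Gee, Geraghty, and Taylor~\cite{BLGGT} and of
Thorne~\cite{Thorne}, and follows the pattern of~\cite{KW} and~\cite{AC}. If $R(\rbar)$ has
maximal dimension, we obtain a point in characteristic zero. The trace of complex conjugation
at that point is then computed by potential automorphy and the theorem of
Taylor~\cite{Taylor}, a technique due to Calegari~\cite{C1,C2}.

\medskip

Section~\ref{section:applications} contains two applications. One is that the finiteness
predicted by the dimension conjecture does hold for those even lifts which are reducible at $p$,
with no restriction on their weights (Theorem~\ref{theorem:reducible}). The other is a
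constraint on Galois groups over $\Q$ which needs no local hypothesis.

\begin{theorem} \label{theorem:SL2}
Let $A$ be a complete Noetherian local ring with finite residue field of characteristic $p > 7$.
If the profinite group $\SL_2(A)$ is the Galois group of a finitely ramified extension of $\Q$,
then $\dim A \le 2$. In particular, there is no such extension with group $\SL_2(\Z_p[[x,y]])$.
\end{theorem}

Rings of dimension one do occur. For example, $\SL_2(\Z_{11})$ is the Galois group of a finitely
ramified extension of $\Q$, by the lifting theorem of~\cite{R} applied to the residual
representation constructed in~\cite{C2}.

\begin{remark}[Conventions]
All representations are continuous, and $\dim$ of a ring means Krull dimension. Coefficient rings
are complete Noetherian local $\OL$-algebras with residue field $k$. A \emph{point} of such a ring is
an $\OL$-algebra map to $\Qbar_p$. Replacing $\OL$ by the integers $\OL'$ of a finite extension
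replaces each deformation ring by its tensor product with $\OL'$. This affects neither its dimension
nor its finiteness over the coefficients, so we enlarge $\OL$ when convenient.
\end{remark}

\section{Local Lifting Rings}

Let $L$ be a finite extension of $\Q_{\ell}$, and let $\rbar: G_L \rightarrow \GL_n(k)$. In this
paragraph and in the statements about $\GL_n$ below, $n$ is arbitrary. Write $\RGL$ for the universal
lifting ring of $\rbar$. If $\rbar$ takes values in $\SO_n(k)$, write $\RSO$ for the quotient
classifying lifts to $\SO_n$. Suppose that $\ell = p$. Let $H = \{H_{\tau}\}$ consist of a set of $n$
distinct integers for each embedding $\tau: L \rightarrow \Qbar_p$, and let $L'/L$ be a finite
extension. By~\cite{Kisin}, there is a reduced $\OL$-flat quotient $R^{H,L'}_{\GL}$ of $\RGL$ whose
points are the lifts which have Hodge--Tate weights $H$ and become crystalline over $L'$.

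\begin{theorem}[Shotton, Kisin, Balaji, Bellovin--Gee] \label{theorem:local} \leavevmode
\begin{enumerate}
\item If $\ell \ne p$, then $\RGL$ is reduced and $\OL$-flat.
\item If $\ell = p$, then $R^{H,L'}_{\GL}[1/p]$ is regular, and each of its irreducible components
has dimension $n^2 + [L:\Q_p]\, n(n-1)/2$.
\item Let $\ell = p$ and $n = 2m+1$, and let $r_0: G_L \rightarrow \SO_n(\OL)$ be a potentially
crystalline lift with distinct Hodge--Tate weights. The potentially crystalline lifts to $\SO_n$ with the
same Hodge type and inertial type as $r_0$ are the points of a reduced $\OL$-flat quotient of $\RSO$.
This quotient is equidimensional of dimension $1 + \dim \SO_n + m^2 [L:\Q_p]$.
\end{enumerate}
\end{theorem}

Part~(1) is Theorem~2.5 of~\cite{Shotton}, and part~(2) is Theorem~3.3.8 of~\cite{Kisin}. For
part~(3), see~\cite{Balaji} and \S3.3 of~\cite{BG}. The number $m^2$ is the dimension of the full flag
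variety of $\SO_n$, which appears because a cocharacter with $n$ distinct weights is regular.

By a \emph{component} for $\rbar$ we mean the quotient by a minimal prime of $\RGL$ (if $\ell \ne p$),
or of some $R^{H,L'}_{\GL}$ (if $\ell = p$). Components are $\OL$-flat domains. Only finitely many will
be in play at any moment, and we take $\OL$ large enough that their generic fibres are geometrically
irreducible. When $\ell = p$, part~(2) shows that a component remains a component when $L'$ is enlarged,
and that distinct components have no point in common.

Following \S1.4 of~\cite{BLGGT}, a potentially crystalline lift with distinct Hodge--Tate weights is
\emph{potentially diagonalizable} if, after restriction to an open subgroup, it lies on the same component
as a direct sum of crystalline characters. If one point of a component is potentially diagonalizable, then
so are all of them, and we apply the same term to the component.

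\begin{lemma} \label{lemma:factor}
Let $C$ be a coefficient ring which is an $\OL$-flat domain, and let $r: G_L \rightarrow \GL_n(C)$ lift
$\rbar$. If $\ell = p$, assume that there exist $H$ and $L'$ such that, at every point of $C$, the
representation $r$ has weights $H$ and becomes crystalline over $L'$. Then $\RGL \rightarrow C$ factors
through a component.
\end{lemma}

\begin{proof}
The ring $C[1/p]$ is a Jacobson domain whose residue fields at maximal ideals are finite over $E$. Hence an
element of $C$ which vanishes at every point is zero. When $\ell = p$, it follows that the map factors through
$R^{H,L'}_{\GL}$. In both cases the kernel is a prime ideal, and so contains a minimal prime.
\end{proof}

For the rest of this section, $\ell = p$ and $\rbar$ takes values in $\SO_n(k)$ with $n = 2m+1$.

\begin{df} \label{df:admissible}
A non-zero quotient $D$ of $\RSO$ is \emph{admissible} if it is reduced and $\OL$-flat, and if there exist
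$H$ and $L'$ such that every point of $D$ is potentially diagonalizable, has weights $H$, and becomes
crystalline over $L'$.
\end{df}

Admissibility is preserved when $\OL$ is enlarged.

\begin{lemma} \label{lemma:codim}
Suppose that $H^2(G_L,\so_n(k)) = 0$, and that $\rbar$ has a potentially diagonalizable lift
$r_0: G_L \rightarrow \SO_n(\OL)$ with distinct Hodge--Tate weights. Then $\RSO$ is regular, and it has an
admissible quotient $D$ with
$$\dim \RSO - \dim D = b\,[L:\Q_p].$$
\end{lemma}

\begin{proof}
There are no obstructions to lifting, so $\RSO$ is a power series ring over $\OL$. By the local Euler
characteristic formula, the number of variables is
$$\dim_k Z^1(G_L,\so_n(k)) = (1 + [L:\Q_p]) \dim \SO_n.$$
Let $D$ be the quotient of the ring in Theorem~\ref{theorem:local}(3) by a minimal prime which vanishes at
$r_0$. All points of $D$ have the same weights, and become crystalline over the same extension. By
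Lemma~\ref{lemma:factor}, they all lie on one component. That component contains $r_0$, so it is potentially
diagonalizable, and $D$ is admissible. The codimension of $D$ is
$[L:\Q_p](\dim \SO_n - m^2)$, and $\dim \SO_n - m^2 = b$.
\end{proof}

We shall impose these conditions on a global ring by means of the following form of Serre's dimension
inequality.

\begin{lemma} \label{lemma:serre}
Let $B \rightarrow A$ be a map of coefficient rings, with $B$ regular, and let $D$ be a non-zero quotient of $B$.
Then
$$\dim (A \otimes_B D) \ge \dim A - (\dim B - \dim D).$$
\end{lemma}

\begin{proof}
Extend the given map to a surjection $B' = B[[x_1,\ldots,x_j]] \rightarrow A$. Choose a prime $\p$ of $B'$
which contains the kernel and satisfies $\dim B'/\p = \dim A$. Choose a prime $\q$ of $B'$ which contains the
kernel of $B \rightarrow D$ and has height $\dim B - \dim D$. Since $B'$ is regular, every minimal prime over
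$\p + \q$ has height at most $\mathrm{ht}(\p) + \mathrm{ht}(\q)$ (\cite{Serre}, Chapter~V, \S B.6, Theorem~3).
Thus $B'/(\p + \q)$ has dimension at least $\dim A - \mathrm{ht}(\q)$. This ring is a quotient of
$A \otimes_B D$.
\end{proof}

\section{Auxiliary lifts and finiteness}

We first state the results of~\cite{BLGGT} in the form that we need. Let
$$\G_n = (\GL_n \times \GL_1) \rtimes \{1,\jmath\}, \qquad
\jmath\,(g,a)\,\jmath^{-1} = (a \cdot {}^t g^{-1},a),$$
be the group of~\cite{CHT}. Its multiplier character is given by $\nu(g,a) = a$ and $\nu(\jmath) = -1$.

Let $K$ be an imaginary CM field with $\zeta_p \notin K$, such that $K/K^{+}$ is unramified at all finite
places. Let $\delta$ be the quadratic character of $K/K^{+}$. Let $T$ be a finite set of finite places of
$K^{+}$ which split in $K$, containing all those above $p$, and choose a place $\tilde{v}$ of $K$ above each
$v \in T$. Suppose that
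$$\sbar: G_{K^{+}} \rightarrow \G_n(k)$$
is unramified outside $T$, that $\nu \circ \sbar = \delta$, and that the preimage of $\GL_n \times \GL_1$ is
$G_K$. We view the restriction of $\sbar$ to $G_K$, and that of any lift, as an $n$-dimensional representation.

Let $\CC = (C_v)_{v \in T}$, where $C_v$ is a component for $\sbar|G_{K_{\tilde{v}}}$. A lift of $\sbar$ is
\emph{of type $\CC$} if it is unramified outside $T$, has multiplier $\delta$, and factors through $C_v$ on
$G_{K_{\tilde{v}}}$ for every $v \in T$. The deformations of type $\CC$ are classified by a ring $R_{\CC}$
(\cite{BLGGT}, \S1.5). We say that a lift to $\Zbar_p$ is \emph{automorphic} if it is attached to a regular
algebraic cuspidal polarized automorphic representation of $\GL_n(\mathbf{A}_K)$ which is unramified above $p$
and outside $T$.

\begin{theorem}[Barnet-Lamb--Gee--Geraghty--Taylor, Thorne] \label{theorem:BLGGT}
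Assume that $p \ge 2(n+1)$, that $\sbar|G_{K(\zeta_p)}$ is absolutely irreducible, and that $C_v$ is
potentially diagonalizable for each $v|p$.
\begin{enumerate}
\item There is a lift $s_0: G_{K^{+}} \rightarrow \G_n(\Zbar_p)$ of type $\CC$.
\item Given such a lift and a finite Galois extension $K^{\mathrm{av}}/K$, there is a finite CM extension
$M/K$, linearly disjoint from $K^{\mathrm{av}}$, such that $s_0|G_{M^{+}}$ is automorphic.
\item If $\sbar$ has an automorphic lift of type $\CC$, then $R_{\CC}$ is finite over $\OL$.
\end{enumerate}
\end{theorem}

Part~(1) is Theorem~4.3.1 of~\cite{BLGGT}, applied to a point of each $C_v$ which lies on no other component.
Part~(2) is Theorem~4.5.1 of~\cite{BLGGT}, together with the local--global compatibility in Theorem~2.1.1 of
that paper. Part~(3) is Theorem~2.3.2 of~\cite{BLGGT}, which is deduced from Theorem~10.1 of~\cite{Thorne}.
The adequacy required there follows from irreducibility because $p \ge 2(n+1)$; see the appendix
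to~\cite{Thorne}.

\medskip

We now return to a totally real field $F$ and a representation $\rbar: G_{F,S} \rightarrow \SO_n(k)$. Fix a
lift of $\rbar$ to $R(\rbar)$ which represents the universal deformation. For each $v|p$, this gives a map to
$R(\rbar)$ from the ring $\RSO$ of $\rbar|G_{F_v}$. Given an admissible quotient $D_v$ for each $v|p$, let $R_D$
be the quotient of $R(\rbar)$ by the ideal generated by the kernels of the maps $\RSO \rightarrow D_v$. Nothing
is imposed at the other places of $S$.

\begin{prop} \label{prop:finite}
Suppose that $p \ge 2(n+1)$, and that $\rbar|G_{F(\zeta_p)}$ is absolutely irreducible. Then $R_D$ is finite
over $\OL$, whatever the values of the $t_v$.
\end{prop}

\begin{proof}
Enlarge $\OL$ so that our convention on components applies at every place of $S$. Since $R_D$ is Noetherian, it
is enough to show that $A = R_D/\q$ is finite over $\OL$ for each minimal prime $\q$. Let
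$r_A: G_{F,S} \rightarrow \SO_n(A)$ be the corresponding lift. Note that $A$ may have characteristic $p$.

\medskip

\emph{Step 1: passage to a CM field.}
Let $N$ be the compositum of $F(\zeta_p)$ and the field cut out by $\rbar$. Choose distinct primes $q_1$ and $q_2$
which are unramified in $N$, and which are congruent to $-1$ modulo $8$ and modulo every prime below $S$. Put
$$K = F(\sqrt{-q_1},\sqrt{-q_2}), \qquad K^{+} = F(\sqrt{q_1 q_2}).$$
Every place of $S$ splits completely in $K$. Since $K = K^{+}(\sqrt{-q_i})$ for both values of $i$, the extension
$K/K^{+}$ is unramified at all finite places. Each quadratic subextension of $K/F$ is ramified above $q_1$ or
$q_2$, so $K$ is linearly disjoint from $N$ over $F$. Hence $\zeta_p \notin K$, and $\rbar|G_{K(\zeta_p)}$ is
absolutely irreducible. Let $T$ be the set of places of $K^{+}$ above $S$.

If $g$ is orthogonal, then $(g,1)$ commutes with $\jmath$. The formula
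$$s_A(\sigma) = \begin{cases} (r_A(\sigma),1) & \sigma \in G_K, \\
(r_A(\sigma),1)\,\jmath & \sigma \in G_{K^{+}} \setminus G_K, \end{cases}$$
therefore defines a homomorphism $G_{K^{+}} \rightarrow \G_n(A)$. It is unramified outside $T$, and its multiplier
is $\delta$ regardless of the images of the complex conjugations under $r_A$. Let $\sbar$ be its reduction.

\medskip

\emph{Step 2: the choice of components.}
Let $v \in T$ lie above $u \in S$, so that $K_{\tilde{v}} = F_u$. If $v \nmid p$, the map $\RGL \rightarrow A$
factors through a component $C_v$, because $A$ is a domain. If $v|p$, the map $D_u \rightarrow A$ factors through the
quotient of $D_u$ by a minimal prime. This quotient is an $\OL$-flat domain whose points are potentially
diagonalizable. By Lemma~\ref{lemma:factor}, the map $\RGL \rightarrow A$ therefore factors through a potentially
diagonalizable component $C_v$. Thus $s_A$ is of type $\CC = (C_v)$.

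\medskip

\emph{Step 3: the auxiliary lift.}
By Theorem~\ref{theorem:BLGGT}(1), there is a lift $s_0$ of $\sbar$ to $\Zbar_p$ of type $\CC$. This lift need not
come from an orthogonal representation. By part~(2) of the same theorem, it becomes automorphic over a CM field $M$
which is linearly disjoint from $NK$ over $K$. The field $M$, the set $T_M$ of places of $M^{+}$ above $T$, and the
representation $\sbar|G_{M^{+}}$ again satisfy the hypotheses of that theorem. For $w \in T_M$ above $v \in T$, let
$\tilde{w}$ be the place of $M$ above both $w$ and $\tilde{v}$.

Enlarge $\OL$ once more, so that $s_0$ is defined over $\OL$ and our convention on components applies at each
$\tilde{w}$, and extend scalars in $A$ accordingly. The ring $A$ may cease to be a domain, but each $C_v$ remains one,
and $s_A$ is still of type $\CC$. Apply Lemma~\ref{lemma:factor} to the restriction to $G_{M_{\tilde{w}}}$ of the
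tautological lift over $C_v$. We obtain a component $C'_w$ through which this restriction factors. Then
$s_0|G_{M^{+}}$ and $s_A|G_{M^{+}}$ are both of type $\CC' = (C'_w)$. For $w|p$, the component $C'_w$ is potentially
diagonalizable, since it contains the restriction of $s_0$. By Theorem~\ref{theorem:BLGGT}(3), the ring $R_{\CC'}$ is
finite over $\OL$. The lift $s_A|G_{M^{+}}$ gives a local homomorphism $R_{\CC'} \rightarrow A$.

\medskip

\emph{Step 4: the ring $A$ is finite over $R_{\CC'}$.}
Let $\m$ be the maximal ideal of $R_{\CC'}$. By Nakayama's lemma for complete rings, it suffices to show that
$A/\m A$ is Artinian. Let $B$ be a quotient of $A/\m A$ which is a domain. We must show that $B = k$.

The lift $r_B|G_M$ is conjugate to $\rbar|G_M$, so $r_B$ has finite image. Its traces are therefore algebraic over
$k$. An element of the local domain $B$ which is algebraic over $k$ generates a subfield of $B$, and this subfield
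embeds in the residue field $k$. Hence the traces of $r_B$ lie in $k$, and agree with those of $\rbar$. As $\rbar$ is
absolutely irreducible, Th\'eor\`eme~1 of~\cite{Carayol} gives $g \in \GL_n(B)$ with $r_B = g\, \rbar\, g^{-1}$. By
Schur's lemma, we may scale $g$ so that $g \equiv 1 \bmod \m_B$.

Both $r_B$ and $\rbar$ are orthogonal, so ${}^t g g$ commutes with the image of $\rbar$. That image spans $M_n(k)$, so
${}^t g g$ is a scalar in $1 + \m_B$. Since $p$ is odd, this scalar has a square root in $1 + \m_B$. Dividing $g$ by
it, we may assume that $g$ lies in the kernel of $\SO_n(B) \rightarrow \SO_n(k)$. Thus $r_B$ is the trivial deformation
of $\rbar$, and the surjection $R(\rbar) \rightarrow B$ factors through $k$. Hence $B = k$.
\end{proof}

\section{The proof of Theorem~\ref{theorem:main}}

Up to this point the real places have played no role. They enter through the following statement, which is the
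potentially diagonalizable case of the argument of~\cite{C1,C2}.

\begin{prop} \label{prop:sign}
Let $n$ be odd, let $p \ge 2(n+1)$, and let $r: G_{F,S} \rightarrow \SO_n(\Zbar_p)$. Assume that
$\rbar|G_{F(\zeta_p)}$ is irreducible, and that $r|G_{F_v}$ is potentially diagonalizable with distinct Hodge--Tate
weights for every $v|p$. Then $r(c)$ has trace $\pm 1$ for every complex conjugation $c$.
\end{prop}

\begin{proof}
The representation $r$ is orthogonal, and its multiplier is trivial, hence totally even. Together with our assumptions,
this is the hypothesis of Theorem~C of~\cite{BLGGT}. So there is a finite totally real extension $F'/F$ such that
$r|G_{F'}$ is attached to a regular algebraic, essentially self-dual, cuspidal automorphic representation of
$\GL_n(\mathbf{A}_{F'})$. For odd $n$, complex conjugation has trace $\pm 1$ in the Galois representation attached to
any such automorphic representation. This is Proposition~A of~\cite{Taylor} when the Galois representation is irreducible,
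and Theorem~A of~\cite{Taibi} in general. Finally, every complex conjugation in $G_F$ lies in $G_{F'}$, because $F'$ is
totally real.
\end{proof}

\begin{corr} \label{corr:artinian}
In the situation of Proposition~\ref{prop:finite}, suppose that $\rbar$ is not totally odd. Then $R_D$ is Artinian.
\end{corr}

\begin{proof}
The ring $R_D$ is finite over $\OL$. If it is not Artinian, then $R_D[1/p] \ne 0$, and there is a map
$R_D \rightarrow \Zbar_p$. Since the $D_v$ are admissible, the corresponding lift $r$ satisfies the hypotheses of
Proposition~\ref{prop:sign}. As $p$ is odd, the eigenspaces of $r(c_v)$ have the same ranks as those of $\rbar(c_v)$, so
the trace of $r(c_v)$ is $t_v$. Hence $t_v = \pm 1$ for every $v$, contrary to our assumption.
\end{proof}

Now let $\rbar$ be as in Theorem~\ref{theorem:main}, and enlarge $\OL$ so that the lifts in condition~(3) are defined over
it. For each $v|p$, Lemma~\ref{lemma:codim} shows that the local ring $\RSO$ is regular, and provides an admissible quotient
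$D_v$ of codimension $b\,[F_v:\Q_p]$. Applying Lemma~\ref{lemma:serre} at each of these places in turn, we find that
$$\dim R(\rbar) \ \le \ \dim R_D + \sum_{v|p} b\,[F_v:\Q_p] \ = \ \dim R_D + b\,[F:\Q].$$
By Proposition~\ref{prop:finite}, we have $\dim R_D \le 1$, which gives the stated upper bound. If $\rbar$ is totally odd, then
this bound coincides with the lower bound~\eqref{eq:lower}. If it is not, then $\dim R_D = 0$ by
Corollary~\ref{corr:artinian}, and so $\dim R(\rbar) \le b\,[F:\Q]$. \qed

\section{Applications to Two-Dimensional Representations}
\label{section:applications}

Any two unimodular quadratic forms of rank three over $\OL$ are similar. The trace form on $\mathfrak{sl}_2$ thus allows us to
regard $\ad^0$ as an isomorphism $\PGL_2 \simeq \SO_3$.

\begin{lemma} \label{lemma:three} \leavevmode
\begin{enumerate}
\item Let $\rhobar$ be a two-dimensional representation of a profinite group over $k$, and let $\psi$ be an $\OL$-valued
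character lifting $\det \rhobar$. Then $\rho \mapsto \ad^0 \rho$ identifies the lifts of $\rhobar$ with determinant $\psi$
with the lifts of $\ad^0 \rhobar$ to $\SO_3$. The same holds for deformations.
\item If $L/\Q_p$ is finite and $\rhobar: G_L \rightarrow \GL_2(k)$, then $\ad^0 \rhobar$ has a potentially diagonalizable lift
to $\SO_3(\Zbar_p)$ with distinct Hodge--Tate weights.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A$ be a coefficient ring. Squaring is an automorphism of $1 + \m_A$. Hence an element of $\PGL_2(A)$ which lifts the class of
$\rhobar(\sigma)$ has exactly one representative in $\GL_2(A)$ which lifts $\rhobar(\sigma)$ and has determinant $\psi(\sigma)$. By
uniqueness, the choice of representatives is compatible with products and with conjugation. This proves~(1).

By Theorem~6.4.4 of~\cite{EG}, the representation $\rhobar$ in~(2) has a crystalline, potentially diagonalizable lift $\rho$ with
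distinct Hodge--Tate weights. At each embedding, the weights of $\ad^0 \rho$ have the form $\{-a,0,a\}$ with $a \ne 0$. After
restriction to an open subgroup, $\rho$ lies on the same component $C$ as a sum $\chi_1 \oplus \chi_2$ of crystalline characters.
Apply Lemma~\ref{lemma:factor} to $\ad^0$ of the tautological lift over $C$. It shows that the restriction of $\ad^0 \rho$ lies on
the same component as $\chi_1 \chi_2^{-1} \oplus 1 \oplus \chi_2 \chi_1^{-1}$.
\end{proof}

\begin{corr} \label{corr:hilbert}
Let $F$ be totally real, let $p > 7$, and let $\rhobar: G_{F,S} \rightarrow \GL_2(k)$ be even at one or more real places. Assume that
$\ad^0 \rhobar|G_{F(\zeta_p)}$ is absolutely irreducible, and that $H^2(G_{F_v},\ad^0 \rhobar) = 0$ for each $v|p$. Then the fixed
determinant deformation ring of $\rhobar$ has dimension at most $2[F:\Q]$.
\end{corr}

\begin{proof}
By Lemma~\ref{lemma:three}, this ring is $R(\rbar)$ for $\rbar = \ad^0 \rhobar$, and condition~(3) of Theorem~\ref{theorem:main} holds.
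We have $\so_3(k) \simeq \ad^0 \rhobar$ and $b = 2$. At an even place $v$, the matrix $\rhobar(c_v)$ is scalar, so $t_v = 3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:Q}]
By Corollary~\ref{corr:hilbert} and local duality, it suffices to show that there is no non-zero $G_p$-equivariant map
$\rhobar \rightarrow \rhobar \otimes \omega$. Such a map cannot be an isomorphism, since taking determinants would give $\omega^2 = 1$.
So it has rank one, and it identifies a quotient character of $\rhobar|G_p$ with $\chi \omega$, for some subcharacter $\chi$ of
$\rhobar|G_p$. As $\chi \omega \ne \chi$, these are the two constituents. Then $\chi^{-1} \otimes \rhobar|G_p$ has the shape excluded by
condition~(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:SL2}]
Let $k$ be the residue field of $A$, and take $\OL = W(k)$. By assumption there is a surjection $\rho: G_{\Q,S} \rightarrow \SL_2(A)$ for
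some finite set $S$ containing $p$. Its reduction $\rhobar$ has trivial determinant, so it is even. The group $\SL_2(k)$ is perfect, so it
is also the image of $G_{\Q(\zeta_p)}$, and condition~(1) of Theorem~\ref{theorem:Q} holds.

If condition~(2) failed, then taking determinants would give $\omega = \chi^2$ for a character $\chi$ of $G_p$. Evaluate both sides at
$-1 \in \Q_p^{\times}$ by local class field theory. The left side gives $-1$ and the right side gives $1$, which is absurd.

Hence $\dim R(\rhobar) \le 2$. Every element of $A$ is the trace of an element of $\SL_2(A)$, so the map $R(\rhobar) \rightarrow A$ is
surjective.
\end{proof}

The dimension conjecture predicts that an even representation of $G_{\Q,S}$ has only finitely many lifts to characteristic zero with a given
determinant. On the locus of lifts which are reducible at $p$, an admissible condition is cut out by one equation instead of two, and our
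method gives the predicted answer.

\begin{theorem} \label{theorem:reducible}
Let $\rhobar$ be as in Theorem~\ref{theorem:Q}. Suppose that the semisimplification of $\rhobar|G_p$ is $\chi_1 \oplus \chi_2$, where
$\chi_1/\chi_2 \notin \{1,\omega,\omega^{-1}\}$. Then, up to conjugation, there are only finitely many lifts
$\rho: G_{\Q,S} \rightarrow \GL_2(\Zbar_p)$ with determinant $\psi$ whose restriction to $G_p$ is reducible.
\end{theorem}

\begin{proof}
There are at most two $G_p$-stable lines in $\rhobar$, and any $\rho$ as in the statement has a stable line lifting one of them. Fix such
a residual line, and number the characters so that $G_p$ acts on it by $\chi_1$.

Consider the lifts of $\rhobar|G_p$ with determinant $\psi$ which preserve a rank one direct summand lifting this line. Since
$\chi_1 \ne \chi_2$, the summand is unique, and these lifts are classified by a quotient $P$ of the local lifting ring, namely the nearly
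ordinary quotient (see~\cite{Til}). Let $\alpha: G_p \rightarrow P^{\times}$ be the character on the summand divided by the character on the
quotient. Choose an integer $a \ge 2$ such that $\chi_1/\chi_2 = \omega^a$ on inertia. On inertia, $\alpha \eps^{-a}$ takes values in the
pro-$p$ group $1 + \m_P$. By local class field theory, it is determined there by its value at a topological generator $\gamma$ of
$1 + p\Z_p$. Thus
$$D = P/(\alpha(\gamma) - \eps(\gamma)^a)$$
is the largest quotient of $P$ over which $\alpha \eps^{-a}$ is unramified.

We claim that $D$ is admissible, when regarded as a quotient of $\RSO$ by Lemma~\ref{lemma:three}. First, it is formally smooth over $\OL$.
Indeed, the summand and the unramified character $\alpha \eps^{-a}$ lift along any small surjection of coefficient rings. The two diagonal
characters are then determined by $\alpha$ and $\psi$, because $p$ is odd. The obstruction to lifting the extension class lies in
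$H^2(G_p,\chi_1/\chi_2)$, which is zero because $\chi_1/\chi_2 \ne \omega$. In particular, $D$ is reduced and $\OL$-flat.

Second, each point of $D$ is a twist of an extension of the trivial character by $\eps^a \mu$, with $\mu$ unramified. For $a \ge 2$, the spaces
$H^1_f(G_p,\eps^a \mu)$ and $H^1(G_p,\eps^a \mu)$ are both one-dimensional, so this extension is crystalline. Its adjoint is therefore
crystalline with weights $\{-a,0,a\}$, and preserves a full flag. It is potentially diagonalizable by Lemma~1.4.3(1) of~\cite{BLGGT}. This
proves the claim.

Let $R_P$ be the quotient of $R(\rhobar)$ obtained by imposing $P$ at $p$. By Corollary~\ref{corr:artinian}, its quotient $R_D$ is Artinian.
Since $R_D$ is cut out in $R_P$ by one equation, we have $\dim R_P \le 1$. Hence $R_P[1/p]$ is a finite $E$-algebra, and has only finitely
many points.
\end{proof}

\section{Some remarks on what remains}

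Theorem~\ref{theorem:Q} leaves two ways in which the dimension conjecture could fail for an even representation of $G_{\Q,S}$. There could be a
one-parameter family of lifts in characteristic zero, or there could be an irreducible component, of dimension one or two, contained in the
special fibre. Our argument excludes neither. The potentially crystalline loci of regular weight have codimension two, so
Lemma~\ref{lemma:serre} does not force a component of Krull dimension two to meet them away from the closed point. Under the hypotheses of
Theorem~\ref{theorem:reducible}, all but finitely many members of a one-parameter family would have to be irreducible at $p$.

The vanishing of the local $H^2$ in Theorem~\ref{theorem:main} is used only to make the local lifting rings regular, as required by
Lemma~\ref{lemma:serre}. Proposition~\ref{prop:finite} and Corollary~\ref{corr:artinian} hold without it. The bound $p \ge 2(n+1)$ is inherited
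from the results of~\cite{BLGGT}.

\end{document}
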